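\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Shepp's criterion and limit sets for random power series on the unit circle}
\author{Claude}
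\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_N(z)=\sum_{n\le N}\eps_na_nz^n$, where the $\eps_n$ are independent random signs and the $a_n=O(n^{-1/2})$ are complex numbers with $\sum|a_n|^2=\infty$. Let $D\subset\CC$ be a smooth bounded domain with first Dirichlet eigenvalue $\lambda(D)$. We prove that there is almost surely a point of the unit circle at which the partial sums eventually remain in $D$ if and only if
\[\sum_{n\ge1}n^{-2}\exp\big(\tfrac14\lambda(D)(|a_1|^2+\cdots+|a_n|^2)\big)<\infty.\]
This is the analogue for power series of Shepp's solution of the Dvoretzky covering problem. We also determine all sets which occur as the limit set of the partial sums at a point of the circle, together with the Hausdorff dimension of the set of points where each occurs. For $a_n=n^{-1/2}$, where Dvoretzky and Erd\H{o}s proved divergence everywhere, the least oscillation of the series on the circle is exactly the first zero of the Bessel function $J_0$.
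\end{abstract}

\maketitle

\section{Introduction}
Let $\eps_1,\eps_2,\ldots$ be independent uniform signs, let $a_n\in\CC$ be fixed, and write
\[P(z)=\sum_{n\ge1}\eps_na_nz^n,\qquad P_N(z)=\sum_{n\le N}\eps_na_nz^n,\qquad V_N=\sum_{n\le N}|a_n|^2.\]
If $V_N\to\infty$, the partial sums at any given point of the unit circle are almost surely unbounded, and the problem is to understand what they can do at exceptional points. Dvoretzky and Erd\H{o}s \cite{DE59} showed that for $|a_n|\gtrsim n^{-1/2}$ there is almost surely no point of convergence on the circle. Answering a question of Erd\H{o}s \cite{Erd61}, Michelen and Sawhney \cite{MS25} showed that for $a_n=o(n^{-1/2})$ points of convergence exist and form a set of dimension $1$. They also observed \cite[Remark~1.3]{MS25} that the borderline case $a_n=n^{-1/2}$ has a finer structure: the series diverges everywhere, yet with high probability its partial sums at some point stay in a large disc. This leaves open how tightly the partial sums can be confined, and which forms of divergence occur.

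The work \cite{DE59} grew out of Dvoretzky's problem \cite{Dvo56} of covering a circle of length $1$ by random arcs of lengths $1>\ell_1\ge\ell_2\ge\cdots$. That problem has an exact answer. Shepp \cite{She72} proved that the circle is almost surely covered if and only if $\sum n^{-2}\exp(\ell_1+\cdots+\ell_n)=\infty$. Our main result is that random power series obey the same criterion. We assume throughout that
\begin{equation}\label{eq:assume}
a_n=O(n^{-1/2})\qquad\text{and}\qquad V_N\to\infty,
\end{equation}
with no regularity condition on the moduli or arguments of the $a_n$. A \emph{smooth domain} is a bounded connected open set $D\subset\CC$ with $C^\infty$ boundary, and $\lambda(D)$ is the first Dirichlet eigenvalue of $-\Delta$ on $D$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assume}, let $D$ be a smooth domain, and consider the series
\begin{equation}\label{eq:shepp}
\sum_{n\ge1}\frac1{n^2}\exp\Big(\frac{\lambda(D)}4\big(|a_1|^2+\cdots+|a_n|^2\big)\Big).
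\end{equation}
If it converges, then almost surely there is $z$ with $|z|=1$ such that $P_N(z)\in D$ for all large $N$. If it diverges, then almost surely every $z$ with $|z|=1$ satisfies $P_N(z)\notin\overline D$ for infinitely many $N$.
\end{theorem}

A disc of radius $r$ has $\lambda=j_0^2/r^2$, where $j_0=2.4048\ldots$ is the first positive zero of $J_0$. Thus for $a_n=n^{-1/2}$, a closed disc traps the partial sums at some point exactly when $r>j_0/2$. If instead $|a_n|^2=n^{-1}(1-b/\log n)$ for large $n$, the disc of radius $j_0/2$ does so exactly when $b>1$.

Our second theorem describes every limit set that the partial sums have on the circle. Let $\mathcal L(z)$ be the set of limit points of $(P_N(z))_{N\ge1}$ in the Riemann sphere. As $a_n\to0$, this is a \emph{continuum}, by which we mean a nonempty compact connected set, possibly a point. For a continuum $K\subset\CC$ let $\lambda(K)\in(0,\infty]$ be the supremum of $\lambda(D)$ over smooth domains $D\supset K$, and set $\lambda(K)=0$ if $\infty\in K$. Define
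\[\beta=\limsup_{N\to\infty}\frac{V_N}{\log N}\in[0,\infty),\]
and use the convention $0\cdot\infty=0$.

\begin{theorem}\label{thm:limit}
Assume \eqref{eq:assume}. Almost surely, the following holds simultaneously for all continua $K$ in the Riemann sphere. The set $\{|z|=1:\mathcal L(z)=K\}$ is nonempty if and only if $\beta\lambda(K)\le4$, and in that case its Hausdorff dimension is $1-\beta\lambda(K)/4$.
\end{theorem}

\begin{corollary}\label{cor:bessel}
Assume \eqref{eq:assume}. Almost surely
\[\min_{|z|=1}\limsup_{M,N\to\infty}|P_M(z)-P_N(z)|=j_0\sqrt\beta\qquad\text{and}\qquad\min_{|z|=1}\limsup_{N\to\infty}|P_N(z)|=\frac{j_0\sqrt\beta}2.\]
If $\beta=0$, then almost surely every $w\in\CC$ is the sum of $P$ on a subset of the circle of Hausdorff dimension $1$.
\end{corollary}

Under \eqref{eq:assume}, the theorems of \cite{DE59} and \cite{MS25} quoted above both follow from the case of Theorem~\ref{thm:limit} in which $K$ is a point. Limit sets of partial sums were studied for lacunary series by Kahane, Weiss and Weiss \cite{KWW63}, who extended a theorem of Paley on prescribed sums. The role of the eigenvalue is parallel to its role in the theory of Brownian slow points of Davis \cite{Dav83}, Greenwood and Perkins \cite{GP83} and Perkins \cite{Per83}. See Bass and Burdzy \cite{BB96} for a critical case of that problem, and Khoshnevisan and Lee \cite{KL26} for fractional Brownian motion.

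\subsection{Outline of proof of Theorem \ref{thm:main}}
Put $\Lambda=\lambda(D)/4$. At a typical point the partial sums resemble a planar Brownian motion at time $V_N$, so they stay in $D$ up to index $N$ with probability about $e^{-\Lambda V_N}$. As in \cite{MS25}, one may think of the surviving arcs of length $1/N$ as a branching process. Its mean population is $Ne^{-\Lambda V_N}$, and \eqref{eq:shepp} is comparable to the sum of the reciprocals of these means over dyadic $N$. For percolation on a spherically symmetric tree, the convergence of such a sum is Lyons's criterion for survival \cite{Lyo92}.

Since \eqref{eq:shepp} is sensitive to arbitrarily slowly growing factors, we need survival probabilities up to constants. To each tuple of points we attach a scale $\kappa$ beyond which the corresponding walks are nearly isotropic and uncorrelated. A discrete It\^o formula then gives estimates whose errors do not accumulate from scale to scale. When \eqref{eq:shepp} converges, these feed into a second moment argument of the kind used by Billard and Kahane for random coverings (see \cite{Kah85}).

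The divergent case is harder. The mean population may tend to infinity, so a union bound fails. The arguments of Shepp and Lyons use a spatial Markov property, which is not available because every sign affects every point of the circle. Instead we follow the normalized mass $W$ of the surviving set, which is almost a martingale. We show that when the surviving set is not too fragmented, $W$ has a fixed chance of growing by a large factor while the sum of the reciprocal means increases by $O(W)$. A nonnegative martingale has only a finite budget for such fluctuations. We then show that fragmentation is unlikely unless $W$ has just dropped, and we count drops using Doob's upcrossing inequality. Together these statements force extinction.

\begin{remark}
The bound $a_n=O(n^{-1/2})$ is used throughout the proof. We do not claim that \eqref{eq:shepp} is the right criterion for coefficient sequences outside this range.
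\end{remark}

\subsection{Notation and organization of the paper}
Let $\TT=\RR/\mathbb Z$, $e(t)=e^{2\pi it}$ and $S_n(t)=P_n(e(t))$. Write $|E|$ for the Lebesgue measure of $E\subset\TT$ and $\cF_n$ for the $\sigma$-field generated by $\eps_1,\ldots,\eps_n$. Put $v_n=|a_n|^2$ and fix $A\ge1$ with $v_n\le A/n$, so that
\begin{equation}\label{eq:V}
V_N-V_M\le A\log(N/M)\qquad(1\le M\le N).
\end{equation}
The positive constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on the sequence $(a_n)$ and on the domain and test function under discussion. They never depend on points of $\TT$.

Sections~\ref{sec:corr} and~\ref{sec:conf} contain the estimates for one, two and three points. The convergent case of Theorem~\ref{thm:main} is proved in Section~\ref{sec:conv}, and the divergent case in Sections~\ref{sec:count}--\ref{sec:finish}. In Section~\ref{sec:limit} we deduce Theorem~\ref{thm:limit} and Corollary~\ref{cor:bessel}.

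\section{Proof of Theorem \ref{thm:main}}

\subsection{Correlation of points}\label{sec:corr}
For $t\in\TT$, let $\kappa_0(t)$ be the least integer $M\ge1$ such that
\[\Big|\sum_{n<j\le n'}w_je(jt)\Big|\le(M/n)^{1/4}\qquad\text{for all }n'>n\ge M,\]
both for $w_j=a_j^2$ and for $w_j=v_j$. If there is no such $M$, put $\kappa_0(t)=\infty$. For $\bt=(t_1,\ldots,t_d)$ with $d\le3$, let $\kappa(\bt)$ be the largest of the numbers $\kappa_0(t_a+t_b)$ with $a\le b$ and $\kappa_0(t_a-t_b)$ with $a\ne b$. The next lemma plays the part of the large sieve estimate in \cite{MS25}.

\begin{lemma}\label{lem:kappa}
For $M\ge1$ we have $|\{t:\kappa(t)>M\}|\lesssim1/M$. If $\kappa(t)\le M$, then $|\{s:\kappa(s,t)>M\}|\lesssim1/M$.
\end{lemma}
\begin{proof}
It suffices to show that $|\{\kappa_0>M\}|\lesssim1/M$ for large integers $M$. Fix $l\ge0$, put $\eta=2^{-l/4}/20$, and cut $(2^lM,2^{l+1}M]$ into $O(1/\eta)$ intervals on each of which $\sum|w_j|\le\eta/4$. By Parseval's identity, the sum of $w_je(jt)$ from $2^lM+1$ to a given cut point exceeds $\eta/4$ in modulus on a set of measure $O(\eta^{-2}2^{-l}/M)$. Hence, outside a set of measure $O(2^{-l/4}/M)$, the sum over every subinterval of $(2^lM,2^{l+1}M]$ has modulus at most $\eta$. If $t$ avoids these sets for all $l$, then summing over dyadic blocks gives $\kappa_0(t)\le M$.
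\end{proof}

Write $\bS_n=(S_n(t_1),\ldots,S_n(t_d))\in\RR^{2d}$, and let $\eps_nb_n=\bS_n-\bS_{n-1}$. The following It\^o formula is an instance of the perturbed test function method (see \cite{Kus84}).

\begin{lemma}\label{lem:ito}
Let $\kappa(\bt)\le M\le N$ and $\eta_n=(\kappa(\bt)/n)^{1/4}$. Let $F(x,u)$ be a function on $\RR^{2d}\times[V_M,V_N]$ whose derivatives of order at most $6$ are $O(1)$. There are functions $F_n=F(\cdot,V_n)+O(\eta_n)$, $M\le n\le N$, such that for $M<n\le N$,
\[\EE F_n(x+\eps_nb_n)=F_{n-1}(x)+v_n\big(\partial_u+\tfrac14\Delta\big)F(x,V_{n-1})+O(v_n\eta_n).\]
\end{lemma}
\begin{proof}
The entries of $b_jb_j^T-\frac12v_jI$ are fixed linear combinations of the real and imaginary parts of $a_j^2e(j(t_a+t_b))$ and, for $a\ne b$, of $v_je(j(t_a-t_b))$. Hence $\Sigma_n=\sum_{j>n}(b_jb_j^T-\frac12v_jI)$ converges and is $O(\eta_n)$. Set $F_n=F(\cdot,V_n)+\frac12\tr(\Sigma_n\nabla^2F(\cdot,V_n))$. Since $v_n\lesssim\eta_n$ and the odd moments of $\eps_n$ vanish, Taylor's theorem gives
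\[\EE F_n(x+\eps_nb_n)=F(x,V_n)+\tfrac12\tr\big((\Sigma_n+b_nb_n^T)\nabla^2F(x,V_n)\big)+O(v_n\eta_n).\]
Now substitute $\Sigma_n+b_nb_n^T=\Sigma_{n-1}+\frac12v_nI$ and expand in $u$ around $V_{n-1}$.
\end{proof}

\subsection{A sharp estimate: the probability of remaining in a domain}\label{sec:conf}
Fix a smooth domain $D$, put $\Lambda=\lambda(D)/4$, and let $h$ be the positive first eigenfunction with $\max h=1$. By Hopf's lemma, $h\asymp\dist(\cdot,D^c)$ on $D$. Let $T_u=e^{\Lambda u}e^{u\Delta_D/4}$, where $\Delta_D$ is the Dirichlet Laplacian, so that $T_uh=h$. Functions on $D$ are understood to vanish outside $D$.

Let $f$ be either $h$ or an element of $C_c^\infty(D)$. The spectral theorem gives $\|\Delta^pT_uf\|_{L^2(D)}\le\|\Delta^pf\|_{L^2(D)}$ for all $p$. By elliptic regularity, $T_uf$ is smooth on $\overline D\times[0,\infty)$, each of its derivatives is bounded there, and it vanishes on $\partial D$. If $f\ge0$ and $f\not\equiv0$, then $T_uf>0$ in $D$ for $u>0$, and $T_uf$ converges uniformly to a positive multiple of $h$. In particular it is bounded below on compact subsets of $D$, uniformly in $u\ge1$.

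We allow the boundary to be perturbed near both ends of the range of indices.

\begin{lemma}\label{lem:conf}
Let $M\le N$ and $0<\omega\le1$, suppose that $\kappa(\bt)\le\omega^4M$, and put
\[\omega_n=\omega\big((M/n)^{1/4}+(n/N)^{1/4}\big).\]
Let $\tau$ be a stopping time such that $\dist(S_n(t_a),D)\lesssim\omega_n$ for all $a$ whenever $M\le n\le N$ and $n<\tau$. Then the following hold on $\{\tau>M\}$.
\begin{enumerate}
\item[(a)] $\PP(\tau>N\mid\cF_M)\lesssim e^{-d\Lambda(V_N-V_M)}$.
\item[(b)] If $\frac12\le V_N-V_M\le2$, then $\PP(\tau>N\mid\cF_M)\lesssim\prod_ah(S_M(t_a))+\omega$.
\item[(c)] Suppose also that on $\{M<\tau\le N\}$ we have $\dist(S_\tau(t_a),D^c)\lesssim\omega_\tau$ for some $a$. Then
\[e^{d\Lambda(V_N-V_M)}\,\EE\Big[\one_{\tau>N}\prod_af(S_N(t_a))\,\Big|\,\cF_M\Big]=\prod_a(T_{V_N-V_M}f)(S_M(t_a))+O(\omega).\]
\end{enumerate}
\end{lemma}
\begin{proof}
We condition on $\cF_M$ throughout. Note that $|a_n|\lesssim\eta_n\le\omega_n$, and that the hypotheses pass to subintervals of $[M,N]$. In this proof we extend functions from $\overline D$ to $\CC$ smoothly, using a fixed bounded linear extension operator. At the positions visited up to time $\tau\wedge N$, this differs from extension by zero by $O(\omega)$.

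For (b), let $\psi$ solve $\frac14\Delta\psi=-1$ in $D$ with zero boundary values, so that $0\le\psi\lesssim h$ in $D$. On $\overline D^d$, the function $F(x,u)=\prod_a(\psi(x_a)+u-V_M)$ is nonnegative, is at least $2^{-d}$ when $u=V_N$, and satisfies $(\partial_u+\frac14\Delta)F=0$. At the positions visited, all three statements hold up to $O(\omega)$. Lemma~\ref{lem:ito} and optional stopping at $\tau\wedge N$ give $2^{-d}\PP(\tau>N)\le F(\bS_M,V_M)+O(\omega)$, which proves (b).

In proving (a), we may replace $\tau$ by the first $n\ge M$ at which some $S_n(t_a)$ is farther than $C\omega_n$ from $D$. So for both (a) and (c) we may assume the hypothesis of (c). Put
\[p_n=\PP(\tau>n),\qquad g_n=e^{d\Lambda(V_n-V_M)},\qquad p^*=\max_{M\le n\le N}g_np_n.\]
Take $F(x,u)=\prod_a(T_{V_N-u}f)(x_a)$, which satisfies $(\partial_u+\frac14\Delta)F=-d\Lambda F$ on $\overline D^d$, and let $H_n=g_nF_n(\bS_n)$. On $\{\tau\ge n\}$, Lemma~\ref{lem:ito} gives $\EE[H_n-H_{n-1}\mid\cF_{n-1}]=O(g_nv_n\omega_n)$. On $\{\tau=n\}$, some $S_n(t_a)$ is within $O(\omega_n)$ of $\partial D$, so $H_n=O(g_n\omega_n)$. Therefore
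\[\big|\EE[H_n\one_{\tau>n}]-\EE[H_{n-1}\one_{\tau>n-1}]\big|\lesssim g_n\omega_n(v_np_{n-1}+p_{n-1}-p_n).\]
By \eqref{eq:V}, the sum of the right side over $n'<n\le2n'\wedge N$ is $O(\omega_{n'}g_{n'}p_{n'})$. The sum of $\omega_{n'}$ over $n'=2^lM\le N$ is $O(\omega)$. Hence
\begin{equation}\label{eq:boot}
g_n\EE[F(\bS_n,V_n)\one_{\tau>n}]=F(\bS_M,V_M)+O(\omega p^*)\qquad(M\le n\le N).
\end{equation}
Both (a) and (c) will follow from $p^*\lesssim1$.

Suppose first that $\omega$ is small. Then $M\ge\omega^{-4}$ is large, so $v_n\le\frac12$ for $n\ge M$. If $V_n-V_M\ge1$, choose $n'\ge M$ with $\frac12\le V_n-V_{n'}\le1$. Apply (b) on $[n',n]$, and then \eqref{eq:boot} at $n'$ with $f=h$, to get $g_np_n\lesssim1+\omega p^*$. This bound is trivial if $V_n-V_M<1$. Thus $p^*\lesssim1+\omega p^*$, and so $p^*\lesssim1$.

For general $\omega$, the hypotheses hold on $[BM,\lfloor N/B\rfloor]$ with $B^{-1/4}\omega$ in place of $\omega$, where $B$ is a large fixed integer. By \eqref{eq:V}, ignoring the indices outside this interval costs only a bounded factor.
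\end{proof}

\begin{corollary}\label{cor:multi}
Let $M\le N$, and let $\mathcal C(t)$ be the event that $\dist(S_n(t),D)\le Cn^{-1/2}$ for $M\le n\le N$. Put
\[q(s,t)=\exp\big(\Lambda(V_{\kappa(s,t)\wedge N}-V_M)_+\big)\]
and $q_{ab}=q(t_a,t_b)$. If $\kappa(t_a)\le M$ for each $a$, then
\[e^{d\Lambda(V_N-V_M)}\,\PP\Big(\bigcap_{a\le d}\mathcal C(t_a)\,\Big|\,\cF_M\Big)\lesssim\begin{cases}q_{12},&d=2,\\ q_{12}q_{13}+q_{12}q_{23}+q_{13}q_{23},&d=3.\end{cases}\]
\end{corollary}
\begin{proof}
Replace each $\kappa(t_a,t_b)$ with $a<b$ by the nearest point of $[M,N]$, and let $M'\le M''$ be the smallest and largest of the resulting numbers. Apply Lemma~\ref{lem:conf}(a) with $\omega=1$ to one point on $[M,M']$, to a pair attaining the minimum on $[M',M'']$, and to all $d$ points on $[M'',N]$. Intervals of length zero are omitted.
\end{proof}

\subsection{The convergent case: constructing a measure}\label{sec:conv}
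We prove a statement in which the domain may change with time, as this will be needed for Theorem~\ref{thm:limit}. Fix an infinite list of pairs $(f,D)$, where $D$ is a smooth domain for which \eqref{eq:shepp} converges and $f\in C_c^\infty(D)$ is nonnegative and not identically zero. An \emph{itinerary} is a sequence $(f_k,D_k)_{k\ge1}$ whose $k$th term is among the first $k$ pairs of the list, and which satisfies $\supp f_{k+1}\subset D_k$. We write $\Lambda_k=\lambda(D_k)/4$.

\begin{proposition}\label{prop:itin}
For each $\delta>0$ there are integers $M_1<M_2<\cdots$ such that the following holds with probability at least $1-\delta$. For every itinerary, the set of $t$ satisfying
\[S_{M_k}(t)\in\supp f_k\quad\text{and}\quad S_n(t)\in D_k\qquad\text{for all }k\ge1\text{ and }M_k\le n\le M_{k+1}\]
is nonempty and has Hausdorff dimension at least $1-\beta\limsup_k\Lambda_k$.
\end{proposition}

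Taking a list in which all the pairs are equal gives the first half of Theorem~\ref{thm:main}.

\begin{proof}
By Lemma~\ref{lem:kappa}, there is a set $U$ with $|U|\ge\frac12$ on which $\kappa(t)$ is bounded. We will choose the $M_k$ successively, with $V_{M_{k+1}}\ge V_{M_k}+1$. At step $k$, constants may depend on the first $k+1$ pairs of the list and on $M_1,\ldots,M_{k-1}$, but not on $M_k$ or $M_{k+1}$.

Given an itinerary, put
\[\Phi_k(t)=e^{\Lambda_k(V_{M_{k+1}}-V_{M_k})}f_{k+1}(S_{M_{k+1}}(t))\,\one\big\{\dist(S_n(t),D_k^c)\ge n^{-1/2}\text{ for }M_k\le n\le M_{k+1}\big\}.\]
Define densities $\rho_k$, vanishing outside $U$, by
\[\rho_1(t)=\frac{f_1(S_{M_1}(t))}{\EE f_1(S_{M_1}(t))},\qquad\rho_{k+1}(t)=\rho_k(t)\,\frac{\Phi_k(t)}{\EE[\Phi_k(t)\mid\cF_{M_k}]},\]
with $\rho_{k+1}(t)=0$ if $\rho_k(t)=0$. If $\rho_k(t)>0$, then $S_{M_k}(t)\in\supp f_k$, and so $\EE[\Phi_k(t)\mid\cF_{M_k}]\asymp1$ by Lemma~\ref{lem:conf}(c), provided $M_k$ is large.

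\emph{The initial mass.} Let $V=V_{M_1}$, and let $M'$ be the first index with $V_{M'}\ge\sqrt V$. Then $M'\gtrsim e^{\sqrt V/A}$. Suppose $d\le2$ and $\kappa(\bt)\le\sqrt{M'}$. Apply Lemma~\ref{lem:ito} on $[M',M_1]$ to $F(x,u)=\prod_a(e^{(V-u)\Delta/4}f_1)(x_a)$, using the heat semigroup of the whole plane. This gives
\[\EE\prod_af_1(S_{M_1}(t_a))=\EE F(\bS_{M'},V_{M'})+O(M'^{-1/8})=(1+o(1))\Big(\frac1{\pi V}\int f_1\Big)^d\]
as $M_1\to\infty$, uniformly in such $\bt$. The last step holds because the heat kernel is $(\pi u)^{-1}e^{-|x|^2/u}$ and $\EE|\bS_{M'}|^2=o(V)$. In particular $\rho_1\lesssim V$. The pairs in $U^2$ with $\kappa(s,t)>\sqrt{M'}$ have measure $o(V^{-2})$. Hence $\int\rho_1$ has mean $|U|$ and variance $o(1)$.

\emph{The increments.} Let $s,t\in U$ and $\kappa=\kappa(s,t)$. On $\{\rho_k(s)\rho_k(t)>0\}$, consider the covariance of $\Phi_k(s)$ and $\Phi_k(t)$ given $\cF_{M_k}$. If $\kappa\le M_k^{1/2}$, it is $O(M_k^{-1/8})$ by Lemma~\ref{lem:conf}(c). In all cases it is $O(\exp(\Lambda_k(V_\kappa-V_{M_k})_+))$ by Corollary~\ref{cor:multi}. For $k\ge2$ we have $\rho_{k-1}\lesssim1$, so the same corollary gives $\EE\rho_k(s)\rho_k(t)\lesssim\exp(\Lambda_{k-1}V_{\kappa\wedge M_k})$. Writing $\Lambda_k^*=\max(\Lambda_{k-1},\Lambda_k)$, we obtain
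\begin{equation}\label{eq:incr}
\big|\EE[(\rho_{k+1}-\rho_k)(s)\,(\rho_{k+1}-\rho_k)(t)]\big|\lesssim\big(M_k^{-1/8}+\one\{\kappa>M_k^{1/2}\}\big)e^{\Lambda_k^*V_\kappa}.
\end{equation}

For $0\le\alpha<1$, define $\|g\|_\alpha^2=\iint g(s)g(t)|e(s)-e(t)|^{-\alpha}\,ds\,dt$. The kernel is positive semidefinite, so $\|\cdot\|_\alpha$ is a seminorm, and $\|g\|_0=|\int g|$. The integral of $|e(s)-e(t)|^{-\alpha}$ over a set of $s$ of measure $x$ is $O_\alpha(x^{1-\alpha})$. So Lemma~\ref{lem:kappa} gives
\[\iint_{U^2}\frac{e^{\Lambda_k^*V_{\kappa(s,t)}}}{|e(s)-e(t)|^\alpha}\,ds\,dt\lesssim_\alpha\sum_{l\ge0}2^{-l(1-\alpha)}e^{\Lambda_k^*V_{2^l}}.\]
This is finite for $\alpha=0$ by the convergence of \eqref{eq:shepp}, and for $\alpha<1-\beta\Lambda_k^*$ by the definition of $\beta$. Let $I_k$ consist of $0$ and the multiples of $1/k!$ in $(0,1-\beta\Lambda_k^*)$. By \eqref{eq:incr} and dominated convergence, for $\alpha\in I_k$ we have $\EE\|\rho_{k+1}-\rho_k\|_\alpha^2\to0$ as $M_k\to\infty$, uniformly in $M_{k+1}$.

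The same holds for $k=1$ with $I_1=\{0\}$. Indeed $\EE\rho_1(s)\rho_1(t)\lesssim V\lesssim\log M_1$, so the right side of \eqref{eq:incr} may be replaced by $VM_1^{-1/8}+\one\{\kappa>M_1^{1/2}\}(V+e^{\Lambda_1V_\kappa})$, whose integral tends to $0$.

\emph{The limit.} There are finitely many choices for the first $k+1$ terms of an itinerary. We may therefore choose the $M_k$ so that, with probability at least $1-\delta$, we have $\int\rho_1\ge\frac13$ and $\|\rho_{k+1}-\rho_k\|_\alpha\le10^{-k}$ for all itineraries, all $k$ and all $\alpha\in I_k$. On this event, fix an itinerary. The masses $\int\rho_k$ converge to a positive number, so the measures $\rho_k\,dt$ have a nonzero weak limit point $\mu$. The conditions $S_{M_k}(t)\in\supp f_k$ and $\dist(S_n(t),D_k^c)\ge n^{-1/2}$ are closed in $t$, so they hold on $\supp\mu$.

Each positive rational $\alpha<1-\beta\limsup\Lambda_k$ belongs to $I_k$ for large $k$. Thus $\|\rho_k\|_\alpha$ is bounded, and $\mu$ has finite $\alpha$-energy by lower semicontinuity. Frostman's energy criterion gives the dimension bound.
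\end{proof}

\subsection{A first moment estimate: counting alive arcs}\label{sec:count}
Fix a smooth domain $D$ and an integer $n_*\ge2$, on which implicit constants may now depend. Let $\mathcal B_n$ be the union of those arcs $[j/n^2,(j+1)/n^2]$ which contain a point $s$ with $S_n(s)\in\overline D$. Define the set of \emph{alive} points by
\[\cA_N=\bigcap_{n_*\le n\le N}\mathcal B_n.\]
A point whose partial sums stay in $\overline D$ from index $n_*$ onwards lies in every $\cA_N$. Since $|S_n'|\lesssim n^{3/2}$, we have $\dist(S_n(t),D)\lesssim n^{-1/2}$ for $t\in\mathcal B_n$. For $t\notin\mathcal B_n$ we have $S_n(t)\notin D$. So the time $\tau(t)=\min\{n\ge n_*:t\notin\mathcal B_n\}$ satisfies both conditions on the stopping time in Lemma~\ref{lem:conf} whenever $M\ge n_*$, and so does $\min_a\tau(t_a)$.

We count alive arcs with a weight which records the size of the derivative:
\[\Gamma_N(t)=\frac1N\sup_{|s-t|\le1/N}|S_N'(s)|,\qquad\chi_N(t)=(1+\Gamma_N(t))\one\{\dist(t,\cA_N)\le1/N\},\qquad Y_N=N\int_\TT\chi_N.\]
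The set $\cA_N$ meets at most $Y_N$ of the arcs $[j/N,(j+1)/N)$, and $Y_N\ge2$ if $\cA_N\ne\emptyset$.

To control derivatives, fix $t$ and $N$, put $n_r=\lfloor2^{-r}N\rfloor$, and for $r\ge1$ let
\[\xi_r=\frac1N\max_{n_r\le n\le n_{r-1}}\ \sup_{|s-t|\le1/N}|S_n'(s)-S_{n_r}'(s)|.\]
These variables are independent. Expanding $e(j(s-t))$ in a power series gives
\[\xi_r\le\sum_{p\ge0}\frac{(2\pi)^{p+1}}{p!}\max_{n\le n_{r-1}}\Big|\sum_{n_r<j\le n}\eps_ja_j(j/N)^{p+1}e(jt)\Big|.\]
By the maximal Azuma--Hoeffding inequality, each maximum has subgaussian norm $O(2^{-r})$. Hence
\begin{equation}\label{eq:xi}
\PP(\xi_r>x)\le2\exp(-c4^rx^2).
\end{equation}
The same bound holds if the block $(n_r,n_{r-1}]$ is shortened.

\begin{lemma}\label{lem:first}
There is $c_0\in(0,\Lambda)$ such that for all $t$ and all $N\ge n_*$,
\[\EE\chi_N(t)\lesssim\pi_N(t):=\exp\big(-c_0V_{\kappa(t)\wedge N}-\Lambda(V_N-V_{\kappa(t)\wedge N})\big).\]
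\end{lemma}
\begin{proof}
Let $\sigma$ be the first $n\ge n_*$ with $\dist(S_n(t),D)>C(n^{-1/2}+(n/N)^{1/4})$, where $C$ is large. In particular $\sigma\ge\tau(t)$. Suppose $\chi_N(t)>0$, and choose $s\in\cA_N$ within $1/N$ of $t$. Let $r$ be the largest index with $\xi_r>2^{-r/4}$, or $r=0$ if there is none. Then $|S_n(s)-S_n(t)|\lesssim(n/N)^{1/4}$ for $n\le n_r$, so $\sigma>n_r$. Also $\Gamma_N(t)\lesssim1+\xi_1+\cdots+\xi_r$. Thus
\begin{equation}\label{eq:path}
\chi_N(t)\lesssim\sum_{r\ge0}\one_{\sigma>n_r}\zeta_r,\qquad\zeta_0=1,\quad\zeta_r=\one\{\xi_r>2^{-r/4}\}(1+\xi_1+\cdots+\xi_r).
\end{equation}
Here $\zeta_r$ is independent of $\cF_{n_r}$, and $\EE\zeta_r\lesssim\exp(-c2^r)$ by \eqref{eq:xi} and Cauchy--Schwarz.

We claim that
\begin{equation}\label{eq:sigma}
\PP(\sigma>n)\lesssim\pi_n(t)\qquad(n\le N).
\end{equation}
At indices in $[n_*,N]$ before $\sigma$, the walk lies in a fixed disc. By the Paley--Zygmund inequality, a block of terms whose variance exceeds a large constant has a sum larger than the diameter of this disc with probability at least $1/12$. Applying this to consecutive blocks up to index $\kappa(t)\wedge n$ gives the first factor in $\pi_n(t)$. Lemma~\ref{lem:conf}(a) with $\omega=1$ gives the second, proving \eqref{eq:sigma}.

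Finally $\pi_{n_r}(t)\le e^{O(r)}\pi_N(t)$ by \eqref{eq:V}, so the lemma follows on taking expectations in \eqref{eq:path}.
\end{proof}

If $(\Lambda-c_0)\beta<1$, then $e^{(\Lambda-c_0)V_n}\lesssim n^{1-c}$. Lemmas~\ref{lem:kappa} and~\ref{lem:first} then give, for all $M\ge1$,
\begin{equation}\label{eq:first}
\int_{\kappa(t)\ge M}\pi_N(t)\,dt\lesssim M^{-c}e^{-\Lambda V_N}\qquad\text{and}\qquad\EE Y_N\lesssim Ne^{-\Lambda V_N}.
\end{equation}

\begin{corollary}\label{cor:upper}
Almost surely, the set of $t$ with $S_n(t)\in\overline D$ for all large $n$ is empty if $\beta\Lambda>1$, and has Hausdorff dimension at most $1-\beta\Lambda$ if $\beta\Lambda\le1$.
\end{corollary}
\begin{proof}
It suffices to treat $\bigcap_N\cA_N$ for each $n_*$. If $\beta\Lambda\le1$ and $\alpha>1-\beta\Lambda$, then \eqref{eq:first} and Fatou's lemma give $\liminf N^{-\alpha}Y_N=0$ almost surely, which proves the dimension bound. If $\beta\Lambda>1$, choose $\Lambda'\in(1/\beta,\Lambda]$ with $(\Lambda'-c_0)\beta<1$. Replacing $\Lambda$ by $\Lambda'$ can only increase $\pi_N$, so $\EE Y_N\lesssim Ne^{-\Lambda'V_N}$. This tends to $0$ along a subsequence.
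\end{proof}

\subsection{The critical case: a martingale and its fluctuations}\label{sec:mart}
From now until the end of Section~\ref{sec:finish}, assume that \eqref{eq:shepp} diverges. We must show that almost surely $\cA_N$ is eventually empty. By the proof of Corollary~\ref{cor:upper} we may assume that $\beta\Lambda\le1$, so that \eqref{eq:first} holds.

We measure time by variance. Set
\[N_k=\min\{n:V_n\ge k\},\qquad m_k=N_ke^{-\Lambda V_{N_k}},\qquad y_k=Y_{N_k},\qquad W_k=e^{\Lambda V_{N_k}}\int_{\cA_{N_k}}h(S_{N_k}(t))\,dt.\]
We consider only $k\ge k_0$, with $k_0$ so large that $N_k\ge n_*$ and $k\le V_{N_k}\le k+\frac14$. Write $\EE_k$ and $\PP_k$ for conditioning on $\cF_{N_k}$. We have
\begin{equation}\label{eq:scales}
N_l/N_k\gtrsim e^{(l-k)/A}\quad(l\ge k),\qquad m_{k+1}\gtrsim m_k,\qquad\sum_k\frac1{m_k}=\infty.
\end{equation}
The last statement holds because the terms of \eqref{eq:shepp} with $N_k\le n<N_{k+1}$ sum to $O(1/m_k)$. If $\liminf m_k=0$, then we are done by \eqref{eq:first}. So we also assume that $m_k\gtrsim1$.

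\begin{lemma}\label{lem:mart}
There is a nonnegative $(\cF_{N_k})$-martingale $\overline W_k$ with $\EE|\overline W_k-W_k|\lesssim e^{-ck}$.
\end{lemma}
\begin{proof}
Let $l\ge k$. By Lemma~\ref{lem:first} and \eqref{eq:first}, the points with $\kappa(t)>N_k^{1/2}$ contribute $O(N_k^{-c})$ to $\EE W_k$ and to $\EE W_l$. By Lemma~\ref{lem:conf}(c), the other points contribute $O(N_k^{-1/8}e^{\Lambda V_{N_k}}|\cA_{N_k}|)$ to $\EE_kW_l-W_k$, and this bound has mean $O(N_k^{-1/8})$. Thus $\EE|\EE_kW_l-W_k|\lesssim e^{-ck}$ uniformly in $l$. By the tower property, $\EE_kW_l$ is Cauchy in $L^1$ as $l\to\infty$. Take $\overline W_k$ to be its limit.
\end{proof}

A set of small measure could still meet many arcs. The next lemma bounds the number of alive arcs by the mass at a slightly earlier time.

\begin{lemma}\label{lem:lag}
Let $k$ be large with $m_k\le k^2$, and let $2\le L\le k/2$. Then $\EE_{k-L}\,y_k\le Cm_k\overline W_{k-L}+\mathcal E$, where $\mathcal E\ge0$ and $\EE\mathcal E\lesssim m_ke^{-cL}$.
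\end{lemma}
\begin{proof}
Put $N=N_k$ and $i=k-L$, and note that $\log N\asymp k$. Let $M=\lceil N^\gamma\rceil$, where $\gamma>0$ is a constant small enough that $M\le N_i$ and $M^3e^{-c_0V_N}\lesssim e^{-ck}$.

We first discard two sets of points. Those with $\kappa(t)>M^{1/2}$ contribute $O(m_kM^{-c})$ to $\EE y_k$, by \eqref{eq:first}. Those within $1/N$ of a fraction $j/n^2$ with $n\le M$ have measure $O(M^3/N)$, and contribute $O(e^{-ck})$ because $\pi_N\le e^{-c_0V_N}$. Both contributions may be included in $\mathcal E$.

Fix one of the remaining points $t$. The endpoints of the arcs making up $\cA_M$ are among the fractions above, so $\chi_N(t)>0$ implies $\tau(t)>M$. We may therefore multiply the right side of \eqref{eq:path} by $\one_{\tau(t)>M}$. The terms with $n_r<N_{i+1}$ have $2^r\gtrsim e^{L/A}$, so by \eqref{eq:sigma} their total expectation is $O(e^{-L}\pi_N(t))$.

Let $\omega=e^{-cL}$ with $c$ small. Then $\kappa(t)\le\omega^4M$ and $(N_{i+1}/N)^{1/4}\lesssim\omega$. Hence $\sigma$ satisfies all the hypotheses of Lemma~\ref{lem:conf} on $[M,N_{i+1}]$ with this $\omega$. For the terms of \eqref{eq:path} with $n_r\ge N_{i+1}$, use part (b) on $[N_i,N_{i+1}]$, and then part (a), with $1$ in place of $\omega$, on $[N_{i+1},n_r]$. Since $\EE\zeta_r\lesssim\exp(-c2^r)$, the total conditional expectation of these terms given $\cF_{N_i}$ is
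\begin{equation}\label{eq:lag}
\lesssim e^{-\Lambda L}\big(h(S_{N_i}(t))+\omega\big)\one\{\sigma>N_i,\ \tau(t)>M\}.
\end{equation}
Next apply part (c) on $[M,N_i]$ with $f=h$, once to $\sigma$ and once to $\tau(t)\le\sigma$. The main terms agree, so subtracting gives
\[\EE\big[h(S_{N_i}(t))\one\{M<\tau(t)\le N_i<\sigma\}\big]\lesssim\omega e^{-\Lambda(V_{N_i}-V_M)}\PP(\tau(t)>M)\lesssim\omega\pi_{N_i}(t).\]
Together with \eqref{eq:sigma}, this shows that the expression in \eqref{eq:lag} equals $e^{-\Lambda L}h(S_{N_i}(t))\one\{t\in\cA_{N_i}\}$ plus a nonnegative error of mean $O(\omega e^{-\Lambda L}\pi_{N_i}(t))$.

Now multiply by $N$ and integrate over $t$. The main term is $O(m_kW_i)$, and the errors have mean $O(m_ke^{-cL})$ by \eqref{eq:first}. Since $i\ge L$, Lemma~\ref{lem:mart} allows us to replace $W_i$ by $\overline W_i$.
\end{proof}

Let $R\ge1$. We call the index $i$ \emph{$R$-good} if $m_i\le i^2$ and
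\begin{gather}
2\le y_i\le Rm_iW_i,\qquad W_i\le R,\label{eq:good1}\\
N_i\,\big|\{t\in\cA_{N_i}:\kappa(t)>N_i^{1/2}\}\big|\le1/R,\qquad\EE_i\sum_{k\ge i}|\overline W_k-W_k|\le i^{-3}.\label{eq:good2}
\end{gather}
This is an event in $\cF_{N_i}$. After a good index, the mass must fluctuate.

\begin{lemma}\label{lem:fluct}
Let $i$ be large in terms of $R$. On the event that $i$ is $R$-good, there is an $\cF_{N_i}$-measurable index $l>i$ such that
\[\sum_{j=i}^l\frac1{m_j}\lesssim_RW_i\qquad\text{and}\qquad\PP_i(W_l\ge16W_i)\gtrsim_R1.\]
\end{lemma}
\begin{proof}
Constants in this proof may depend on $R$. Put $Z=m_iW_i=N_i\int_{\cA_{N_i}}h(S_{N_i})$, so that $Z\ge2/R$. With $\delta=1/(8R)$, let
\[E=\big\{t\in\cA_{N_i}:\kappa(t)\le N_i^{1/2},\ h(S_{N_i}(t))\ge\delta,\ \Gamma_{N_i}(t)\le1/\delta\big\}.\]
The points failing these three conditions contribute at most $1/R+2\delta y_i\le3Z/4$ to $Z$. Hence
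\begin{equation}\label{eq:E}
Z/4\le N_i|E|\le y_i\le RZ,\qquad\text{and so}\qquad|E|\asymp e^{-\Lambda i}W_i.
\end{equation}
For any $l\ge i$, define
\[\Phi(t)=e^{\Lambda(V_{N_l}-V_{N_i})}h(S_{N_l}(t))\one\{t\in\cA_{N_l}\},\qquad X=\frac1{|E|}\int_E\Phi,\qquad\Theta=\frac1{W_i}\sum_{j=i}^l\frac1{m_j}.\]
By \eqref{eq:E}, $W_l\ge W_iX/4$ and $\sum_{j=i}^le^{\Lambda(j-i)}/N_j\asymp|E|\Theta$. We will show that, uniformly in $l$,
\begin{equation}\label{eq:moments}
\EE_iX^2\gtrsim\Theta\qquad\text{and}\qquad\EE_iX^3\lesssim(1+\Theta)^2.
\end{equation}

These bounds imply the lemma. Take a large constant $B>R$, and let $l$ be the first index with $\Theta\ge B$, which exists by \eqref{eq:scales}. We have $l>i$ because $1/Z\le R/2$, and $\Theta\lesssim B$ because $m_l\gtrsim m_{l-1}$. If $B$ is large enough then $\EE_iX^2\ge2\cdot64^2$, and H\"older's inequality gives $64^2\le(\EE_iX^3)^{2/3}\PP_i(X\ge64)^{1/3}$. Thus $\PP_i(X\ge64)\gtrsim1$.

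\emph{The third moment.} Apply Corollary~\ref{cor:multi} on $[N_i,N_l]$. For $t\in E$, Lemma~\ref{lem:kappa} gives
\[\int_Eq(s,t)\,ds\lesssim|E|+\sum_{j=i}^{l-1}\frac{e^{\Lambda(j-i)}}{N_j}\lesssim|E|(1+\Theta).\]
Integrating each of the three products in that corollary over $E^3$ gives the second bound in \eqref{eq:moments}.

\emph{There are many close pairs.} For $0<x\le1/N_i$, the set $E$ is covered by at most $2y_i/(N_ix)$ disjoint arcs of length at most $x$. By Cauchy--Schwarz and \eqref{eq:E}, the pairs in $E^2$ at distance at most $x$ have measure at least $x|E|/(8R)$. Let $\theta$ be a small constant, and for $i\le j\le l$ put
\[\Pi_j=\big\{(s,t)\in E^2:\theta^2/N_j<|s-t|\le\theta/N_j,\ \kappa(s,t)\le\theta^{-2}N_j\big\}.\]
By Lemma~\ref{lem:kappa}, $\Pi_j$ has measure at least $(\theta/(8R)-O(\theta^2))|E|/N_j$. By \eqref{eq:scales}, each pair lies in $O(\log(1/\theta))$ of the sets $\Pi_j$. The first bound in \eqref{eq:moments} therefore follows if, for a sufficiently small fixed $\theta$,
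\begin{equation}\label{eq:pair}
\EE_i[\Phi(s)\Phi(t)]\gtrsim e^{\Lambda(j-i)}\qquad\text{for }(s,t)\in\Pi_j.
\end{equation}

\emph{Close pairs survive together until $N_j$.} Put $\omega=\theta^{1/2}$ and $g=e^{-\Lambda(V_{N_j}-V_{N_i})}$. Let $\tau'$ be the first $n\ge N_i$ with $\dist(S_n(t),D^c)\le\omega(n/N_j)^{1/4}$. For $\theta$ small and $i$ large, we have $\tau'>N_i$ and $\kappa(t)\le\omega^4N_i$. Lemma~\ref{lem:conf} then gives $\EE_i[h(S_{N_j}(t))\one_{\tau'>N_j}]\ge\delta g/2$ and $\PP_i(\tau'>N_j)\le Cg$, with $C$ independent of $\theta$. So with probability at least $\delta g/4$,
\[\tau'>N_j\qquad\text{and}\qquad h(S_{N_j}(t))\ge\delta/(4C).\]
Form the variables $\xi_r$ for the point $t$ and $N=N_j$, using only terms of index greater than $N_i$. By Lemma~\ref{lem:conf}(a) up to the start of block $r$, and by \eqref{eq:xi},
\[\PP_i\big(\tau'>N_j,\ \xi_r>\theta^{-1/4}2^{-r/4}\big)\lesssim g\,e^{O(r)}\exp(-c\theta^{-1/2}2^r).\]
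For small $\theta$, these probabilities sum to at most $\delta g/8$. If no $\xi_r$ exceeds $\theta^{-1/4}2^{-r/4}$, then for $N_i\le n\le N_j$,
\[|S_n(s)-S_n(t)|\le\frac{\theta N_i}{\delta N_j}+O(\theta^{3/4})(n/N_j)^{1/4}\le\omega(n/N_j)^{1/4}.\]
Here we used $\Gamma_{N_i}(t)\le1/\delta$ for the terms up to $N_i$. Now fix $\theta$ sufficiently small. We have shown that with probability at least $\delta g/8$, both walks stay in $D$ on $[N_i,N_j]$ and finish at distance at least $\delta'$ from $D^c$, where $\delta'\gtrsim1$.

\emph{The pair then decouples.} Let $N'=\min(N_l,B'N_j)$, where $B'$ is a large fixed integer. We claim that with probability $\gtrsim_{B'}1$, neither walk moves by more than $\delta'/2$ during $[N_j,N']$.

The joint walk in $\RR^4$ has total variance $O_{B'}(1)$ on this range. For a fixed $J$ and large $i$, split the range into at most $J$ blocks, each of variance $O_{B'}(1/J)$. By Kolmogorov's inequality, with probability at least $2^{-J}$ all partial sums within each block are $O_{B'}(J^{-1/2})$. This event is preserved by reversing all the signs in a block. By a theorem of B\'ar\'any and Grinberg \cite{BG81}, any sequence of vectors of norm at most $1$ in $\RR^4$ can be signed so that all partial sums have norm at most $8$. Applying this to the block sums, we see that with probability at least $4^{-J}$ the whole walk moves by $O_{B'}(J^{-1/2})$. Taking $J$ large proves the claim.

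If $N'<N_l$, apply Lemma~\ref{lem:conf}(c) to $(s,t)$ on $[N',N_l]$ with $f=h$, using $(\theta^2B')^{-1/4}$ as the parameter $\omega$. For $B'$ large in terms of $\theta$ and $\delta'$, the error is at most half of the main term. If $N'=N_l$, this step is not needed. In either case
\[\EE_i[\Phi(s)\Phi(t)]\gtrsim e^{2\Lambda(V_{N_l}-V_{N_i})}\cdot g\cdot e^{-2\Lambda(V_{N_l}-V_{N'})}\ge1/g,\]
which proves \eqref{eq:pair}.
\end{proof}

\subsection{Completing the proof}\label{sec:finish}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to finish the divergent case, under the assumptions of Section~\ref{sec:mart}. We first show that for every $R$,
\begin{equation}\label{eq:budget}
\sum_i\frac{\PP(i\text{ is }R\text{-good})}{m_i}<\infty.
\end{equation}
Suppose that $i$ is large and $R$-good, and let $l$ be given by Lemma~\ref{lem:fluct}. Since $W_i\ge2/(Ri^2)$, the second condition in \eqref{eq:good2} shows that $W_i/2\le\overline W_i\le2W_i$ and $\PP_i(|\overline W_l-W_l|>8W_i)\le R/i$. Thus $Q=\overline W_l/\overline W_i$ satisfies $\EE_iQ=1$ and $\PP_i(Q\ge4)\gtrsim_R1$. We have $1-\EE_i\sqrt Q=\frac12\EE_i(\sqrt Q-1)^2$. Using also $W_i\le R$, we get
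\[\overline W_i^{1/2}-\EE_i\overline W_l^{1/2}\gtrsim_R\overline W_i^{1/2}\gtrsim_RW_i\gtrsim_R\sum_{j=i}^l\frac1{m_j}.\]
Starting from a large index, define stopping times $i_1<l_1<i_2<l_2<\cdots$ by letting $i_a$ be the next $R$-good index and $l_a$ the corresponding value of $l$. The sequence ends if there is no further good index. Optional stopping for the nonnegative supermartingale $\overline W_k^{1/2}$ gives
\[\EE\sum_a\sum_{j=i_a}^{l_a}\frac1{m_j}\lesssim_R\EE\overline W_{k_0}^{1/2}<\infty.\]
Every large $R$-good index lies in one of the intervals $[i_a,l_a]$, so \eqref{eq:budget} follows.

Now suppose that $p=\PP(\cA_N\ne\emptyset\text{ for all }N)>0$. Consider large $k$ with $m_k\le k^2$, and note that the sum of $1/m_k$ over these $k$ still diverges. Call $\nu=\lceil\log(2+m_k)\rceil$ the \emph{level} of $k$. Put $L=L_0\nu$, where the integer $L_0\ge2$ is so large that Lemma~\ref{lem:lag} gives $\EE\mathcal E\le(p/10)^2$. By Markov's inequality and Doob's maximal inequality, for a large constant $R_0$ each of the bounds
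\[y_k\le\frac{10}p\,\EE_{k-L}\,y_k,\qquad\mathcal E\le\frac p{10},\qquad\sup_j\overline W_j\le R_0\]
fails with probability at most $p/10$. After increasing $R_0$, we conclude that with probability at least $7p/10$,
\begin{equation}\label{eq:typical}
2\le y_k\le R_0m_k\overline W_{k-L}\qquad\text{and}\qquad\sup_j\overline W_j\le R_0.
\end{equation}

Take $R=8R_0$. By \eqref{eq:first} and Lemma~\ref{lem:mart}, condition \eqref{eq:good2} holds at $k$ with probability $1-o(1)$. Call $k$ a \emph{drop} if
\[\frac2{R_0m_k}\le\overline W_{k-L}\le R_0\qquad\text{and}\qquad\overline W_k\le\tfrac14\overline W_{k-L}.\]
Suppose \eqref{eq:typical} and \eqref{eq:good2} hold and $k$ is not a drop. Then $2\le y_k\le4R_0m_k\overline W_k$. In particular $\overline W_k\ge1/(2R_0k^2)$, so $\overline W_k/2\le W_k\le2\overline W_k$, and $k$ is $R$-good. Hence
\begin{equation}\label{eq:either}
\PP(k\text{ is }R\text{-good})+\PP(k\text{ is a drop})\ge p/2.
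\end{equation}

Finally we count drops. If $k$ is a drop of level $\nu$, then between times $k-L$ and $k$ the martingale $\overline W$ crosses downwards one of $O(\nu)$ fixed intervals of the form $[2^a,2^{a+1}]$. By Doob's upcrossing inequality, the expected number of downcrossings of each such interval is at most $2$. Drops of level $\nu$ in the same residue class modulo $L$ use non-overlapping intervals of time. So the expected number of drops of level $\nu$ is $O(\nu^2)$, with a constant depending on $L_0$ and $R_0$. As $m_k\gtrsim1$, we have $1/m_k\lesssim e^{-\nu}$, and therefore
\[\sum_k\frac{\PP(k\text{ is a drop})}{m_k}\lesssim\sum_{\nu\ge1}\nu^2e^{-\nu}<\infty.\]
Together with \eqref{eq:budget} and \eqref{eq:either}, this contradicts the divergence of $\sum1/m_k$. Thus $p=0$, and a union over $n_*$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}
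Both probabilistic inputs, Proposition~\ref{prop:itin} and Corollary~\ref{cor:upper}, are now in place. It remains to approximate all continua using countably many domains.

\subsection*{A countable family of domains}
There is a countable family $\mathfrak D$ of smooth domains with the following property: whenever $Q$ is a compact subset of a connected open set $O\subset\CC$, some $D\in\mathfrak D$ satisfies $Q\subset D\subset\overline D\subset O$. Indeed, every connected open set is exhausted by smooth domains. It suffices to choose one such $D$ for each pair in which $Q$ is a finite union of closed rational discs and $O$ is a connected finite union of open rational discs.

For each closed rational disc $B$, fix a smooth function $f_B\ge0$ with support $B$. Consider all pairs $(f_B,D)$ with $B\subset D\in\mathfrak D$ and $\beta\lambda(D)<4$. The series \eqref{eq:shepp} converges for these domains. For each such pair, fix a list of all the pairs which begins with it. Almost surely, the conclusion of Proposition~\ref{prop:itin} holds for each of these lists for some sequence $(M_k)$, and the conclusion of Corollary~\ref{cor:upper} holds for every $D\in\mathfrak D$. We work on this event.

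\subsection*{Prescribing the limit set}
\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Suppose that $\mathcal L(z)=K\subset\CC$. Then the partial sums at $z$ eventually lie in each $D\in\mathfrak D$ containing $K$. By domain monotonicity, the supremum of $\lambda(D)$ over these domains is $\lambda(K)$. Corollary~\ref{cor:upper} therefore gives both the necessity of $\beta\lambda(K)\le4$ and the upper bound on the dimension. Both statements are trivial if $\infty\in K$.

Conversely, let $K$ be a continuum with $\beta\lambda(K)\le4$. Choose $x_j\in K$ so that every point of $K$ is a limit point of the sequence $(x_j)$. Let $O_j$ be the set of points of $\CC$ at spherical distance less than $1/j$ from $K$, which is open and connected. Let $B_j$ be a closed rational disc all of whose points are at spherical distance less than $1/j$ from $x_j$. Choose $D_j\in\mathfrak D$ with
\[B_j\cup B_{j+1}\subset D_j\subset O_j,\]
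subject to one more requirement. If $\infty\notin K$, we require $K\subset D_j$. There is then a smooth domain containing $K$ whose closure lies in $D_j$, so $\lambda(D_j)<\lambda(K)$ by strict domain monotonicity. If $\infty\in K$, we require $D_j$ to contain a disc of radius $j+2\sqrt\beta$. In both cases $\beta\lambda(D_j)<4$ and $\limsup\lambda(D_j)\le\lambda(K)$.

By repeating each term sufficiently often, we turn $(f_{B_j},D_j)_{j\ge1}$ into an itinerary for the list beginning with $(f_{B_1},D_1)$. Proposition~\ref{prop:itin} gives a nonempty set of points, of dimension at least $1-\beta\lambda(K)/4$, which follow this itinerary. At each such point the partial sums eventually lie in every $O_j$, and they visit $B_1,B_2,\ldots$ in order. Their limit set is therefore exactly $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bessel}]
The quantity $\limsup_{M,N}|P_M(z)-P_N(z)|$ is infinite if $\infty\in\mathcal L(z)$, and otherwise equals the diameter of $\mathcal L(z)$. A continuum $K\subset\CC$ of diameter $x$ lies in smooth domains of diameter at most $x+\delta$, for every $\delta>0$. The isodiametric inequality bounds their area by $\pi(x+\delta)^2/4$. The Faber--Krahn inequality $\lambda(D)\ge\pi j_0^2/\operatorname{area}(D)$ then gives $\lambda(K)\ge4j_0^2/x^2$. By Theorem~\ref{thm:limit}, every bounded limit set has diameter at least $j_0\sqrt\beta$, which gives both lower bounds.

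Both bounds are attained at any point whose limit set is $\{|w|\le j_0\sqrt\beta/2\}$, and such points exist by Theorem~\ref{thm:limit}. The final assertion is the case $K=\{w\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG81} I.~B\'ar\'any and V.~S.~Grinberg, \emph{On some combinatorial questions in finite-dimensional spaces}, Linear Algebra Appl. \textbf{41} (1981), 1--9.
\bibitem{BB96} R.~F.~Bass and K.~Burdzy, \emph{A critical case for Brownian slow points}, Probab. Theory Related Fields \textbf{105} (1996), 85--108.
\bibitem{Dav83} B.~Davis, \emph{On Brownian slow points}, Z. Wahrsch. Verw. Gebiete \textbf{64} (1983), 359--367.
\bibitem{Dvo56} A.~Dvoretzky, \emph{On covering a circle by randomly placed arcs}, Proc. Nat. Acad. Sci. U.S.A. \textbf{42} (1956), 199--203.
\bibitem{DE59} A.~Dvoretzky and P.~Erd\H{o}s, \emph{Divergence of random power series}, Michigan Math. J. \textbf{6} (1959), 343--347.
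\bibitem{Erd61} P.~Erd\H{o}s, \emph{Some unsolved problems}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{6} (1961), 221--254.
\bibitem{GP83} P.~Greenwood and E.~Perkins, \emph{A conditioned limit theorem for random walk and Brownian local time on square root boundaries}, Ann. Probab. \textbf{11} (1983), 227--261.
\bibitem{Kah85} J.-P.~Kahane, \emph{Some random series of functions}, second ed., Cambridge University Press, 1985.
\bibitem{KWW63} J.-P.~Kahane, M.~Weiss and G.~Weiss, \emph{On lacunary power series}, Ark. Mat. \textbf{5} (1963), 1--26.
\bibitem{KL26} D.~Khoshnevisan and C.~Y.~Lee, \emph{On the slow points of fractional Brownian motion}, arXiv:2603.07483.
\bibitem{Kus84} H.~J.~Kushner, \emph{Approximation and weak convergence methods for random processes, with applications to stochastic systems theory}, MIT Press, 1984.
\bibitem{Lyo92} R.~Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. \textbf{20} (1992), 2043--2088.
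\bibitem{MS25} M.~Michelen and M.~Sawhney, \emph{Convergent points for random power series on the unit circle}, arXiv:2509.02729.
\bibitem{Per83} E.~Perkins, \emph{On the Hausdorff dimension of the Brownian slow points}, Z. Wahrsch. Verw. Gebiete \textbf{64} (1983), 369--399.
\bibitem{She72} L.~A.~Shepp, \emph{Covering the circle with random arcs}, Israel J. Math. \textbf{11} (1972), 328--345.
\end{thebibliography}

\end{document}
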